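\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}
\title[Spectral rigidity without the K\"ahler condition]{Spectral rigidity of complex projective spaces without the K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
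We prove that the spectrum of the Laplacian on $p$-forms determines $\CP^n$ with the Fubini--Study metric among all closed connected Riemannian manifolds, for every $p$ outside an explicit set of at most $2\sqrt n+5$ degrees. Any two distinct, non-complementary degrees strictly between $0$ and $2n$ suffice, without exception. Among Einstein manifolds any one degree suffices, including $p=0$, except possibly for $(p,n)=(2,8),(14,8)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Throughout, $(M,g)$ is a closed connected Riemannian manifold, not necessarily orientable. We write $\Spec^p(M)$ for the eigenvalues, with multiplicity, of $\Delta=d\delta+\delta d$ on $p$-forms. The space $\CP^n$ carries the Fubini--Study metric of holomorphic sectional curvature $4$.

\begin{question}\label{question}
Let $n\ge2$ and $0\le p\le 2n$. If $\Spec^p(M)=\Spec^p(\CP^n)$, must $M$ be isometric to $\CP^n$?
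\end{question}

This has mostly been studied under the assumption that $M$ is \emph{K\"ahler}. After the work of Tanno \cite{Ta1,Ta2} and Chen--Vanhecke \cite{CV} for $p\le2$, Li \cite[Theorem 1.2]{Li} settled the K\"ahler case for even $p$ with $2\le p\le 2n-2$ and
\begin{equation}\label{pell}
3(n-p)^2\ne n(n+1).
\end{equation}
See \cite{LSZ} for further results under Einstein-type conditions. Recently Liu and Xu \cite{LX} settled the K\"ahler case for all $(p,n)$. The proofs of Li and of Liu--Xu express curvature integrals through Chern classes, which is not possible for a general metric. The analogue of Question \ref{question} for $\RP^n$ was answered by Liu--Xu--Zhi \cite{LXZ}, using a rigidity theorem for periodic geodesic flows that has no known counterpart for $\CP^n$.

Our purpose is to remove the K\"ahler assumption. Nothing is assumed about the topology of $M$.

\begin{theorem}\label{main}
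Let $n\ge3$ and $0<p<2n$. Suppose that $(p,n)\ne(2,8),(14,8)$ and
\begin{equation}\label{range}
(n-p)^2>n,\qquad |n^2-3(n-p)^2|\ge n.
\end{equation}
If $\Spec^p(M)=\Spec^p(\CP^n)$, then $M$ is isometric to $\CP^n$.
\end{theorem}

For each $n$ the second inequality in \eqref{range} fails for at most one value of $|n-p|$. So at most $2\sqrt n+5$ of the $2n+1$ degrees are left out. For fixed $p\ge1$ the theorem applies to all $n\ge3p$, apart from $(2,8)$. It also covers all the pairs that violate \eqref{pell}. The next result reaches the remaining degrees.

\begin{theorem}\label{second}
Let $n\ge2$. Then $M$ is isometric to $\CP^n$ in each of the following cases.
\begin{enumerate}
\item $M$ has the spectrum of $\CP^n$ in two degrees $0<p,p'<2n$ with $p'\notin\{p,2n-p\}$.
\item $M$ is Einstein and has the spectrum of $\CP^n$ in one degree $0\le p\le2n$, where $(p,n)\ne(2,8),(14,8)$.
\end{enumerate}
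\end{theorem}

\begin{corollary}\label{two}
For $p=2$, Question \ref{question} has an affirmative answer for all $n\ge2$ other than possibly $5$ and $8$.
\end{corollary}

We do not answer Question \ref{question} in full. The degrees $0$ and $2n$, the degrees within $\sqrt n$ of the middle, and the other excluded pairs are not settled here beyond what is stated above. We know no counterexample.

We start from two ideas of Liu--Xu \cite{LX}: Egorov's theorem makes the geodesic flow periodic, and Krawtchouk polynomials together with a topological obstruction identify its holonomy. We then add two ingredients. The first is a sharp $L^2$ curvature estimate, which replaces the Chern class identities. The second is that one spectrum determines the first heat coefficients of the exact and the coexact $p$-forms \emph{separately}. This comes from an algebraic rigidity property of a matrix-valued band invariant, in the sense of Weinstein and Colin de Verdi\`ere \cite{We,Co} (see also \cite{Ze}).

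\subsection*{Outline of this paper}
Section \ref{s2} proves the curvature estimate. Section \ref{s3} contains the analytic and topological preliminaries, and Section \ref{s4} proves the main results. Three technical statements, Propositions \ref{kraw}, \ref{algebra} and \ref{sign}, are proved in the Appendix.

\section{A curvature estimate for periodic geodesic flows}\label{s2}

\subsection{Notation and statement}
Let $\dim M=m=2n\ge4$. Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$, and let $R_v=R(\cdot,v)v$ act on $v^\perp$. If $\phi_\pi=\mathrm{id}$, then $H=H_v$ denotes parallel transport along the closed geodesic $\gamma_v|_{[0,\pi]}$. We write $\av$ for mean values and $s$ for the scalar curvature. For a scalar curvature invariant $f$ put $[f]=\av_Mf-f(\CP^n)$, and set
\[
\cS=[s^2],\qquad \cR=[|\Ric|^2],\qquad \cJ=[|\Ric|^2+\tfrac32|R|^2].
\]

\begin{proposition}\label{curv}
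If $\phi_\pi=\mathrm{id}$ and $[s]=0$, then
\begin{equation}\label{ineq}
\cS\ge0,\qquad m\cR\ge\cS,\qquad \cJ\ge\frac{\cS+2\cR}{4(m-1)}.
\end{equation}
If moreover $\cJ=0$, then the universal cover of $M$ is isometric to $\CP^n$.
\end{proposition}

The period $\pi$ need not be the least period of any geodesic. As in Green's theorem \cite{Gr}, we prove an inequality along each geodesic and integrate it over $SM$.

\subsection{Proof of Proposition \ref{curv}}
On $\CP^n$ the operator $R_v$ has eigenvalues $4,1,\dots,1$. Since $[s]=0$, we have $\cS=\av(s-m(m+2))^2$ and $\cR=\av|\Ric-(m+2)g|^2$. This gives the first two inequalities. The function $\eta(v)=\Ric(v,v)-m-2$ has mean zero, and the fourth moments of the sphere give
\[
\cJ=m(m+2)\big(\av_{SM}|R_v|^2-m-14\big),\qquad \cS+2\cR=m(m+2)\av_{SM}\eta^2.
\]
So we must show that
\begin{equation}\label{goal}
\av|R_v|^2-m-14\ge\frac{\av\eta^2}{4(m-1)}.
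\end{equation}

Consider the index form $I(Y)=\int_0^\pi(|Y'|^2-\langle R_{\gamma'}Y,Y\rangle)\,dt$ on periodic normal fields along a geodesic $\gamma$. All normal Jacobi fields are periodic, so the nullity is constant on $SM$. Hence the index $j$ is constant too. Every periodic field is the sum of a Jacobi field and a field vanishing at $0$ and $\pi$. Thus $j$ is also the index with Dirichlet conditions, for which the nullity is $m-1$.

\smallskip\noindent\textbf{Case 1: $j\ge2$.}
We use the Birman--Schwinger argument. In a parallel frame, $I\le0$ on a space of Dirichlet fields of dimension $m+1$. Hence $I\le0$ on a two-dimensional space of such fields whose first Fourier sine coefficient vanishes. Put $V=R_{\gamma'}-1$, and let $G$ be the operator with kernel
\[
G(t,t')=\frac2\pi\sum_{k\ge2}\frac{\sin kt\,\sin kt'}{k^2-1}.
\]
Then $G^{1/2}VG^{1/2}$ has two eigenvalues $\ge1$. Taking its Hilbert--Schmidt norm,
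\[
2\le\iint G(t,t')^2|V(t)||V(t')|\,dt\,dt'.
\]
Averaging over $SM$ gives $2\le\av|V|^2\sum_{k\ge2}(k^2-1)^{-2}$. The sum is $\pi^2/12-11/16<1/7$, so $\av|V|^2>14$. Since $\av\tr V=3$, the left side of \eqref{goal} equals $\av|V|^2-9>\frac14\av|V|^2$. Also $\av\eta^2\le\av(\tr V)^2\le(m-1)\av|V|^2$. So \eqref{goal} holds strictly.

\smallskip\noindent\textbf{Case 2: $j\le1$.}
Choose a parallel unitary frame $e_a$ of the complexified normal bundle with $He_a=e^{i\pi x_a}e_a$ and $|x_a|\le1$. The fields $w_a=e^{-ix_at}e_a$ are periodic, and $|w_a'|\le1$. If $j=0$, then $\sum I(w_a)\ge0$ gives $\av\eta\le-3$, which is false. So $j=1$.

Let $A$ be the Jacobi tensor with $A(0)=0$ and $A'(0)=1$. Its determinant changes sign exactly once in $(0,\pi)$, and is asymptotic to $(t-\pi)^{m-1}\det H$ at $\pi$. Therefore $\det H=1$. Since $m-1$ is odd, we may take $w_1=u$ to be a real parallel periodic field.

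Put $E=R_{\gamma'}-1-3u\otimes u$. Write the mean along $\gamma$ of its matrix in the frame $(w_a)$ as
\[
\bar E=\begin{pmatrix}k-4&b^*\\ b&D\end{pmatrix}.
\]
Testing $I$ on constant combinations of the $w_a$ shows that $\left(\begin{smallmatrix}k&b^*\\ b&D\end{smallmatrix}\right)$ has at most one positive eigenvalue. With $\mu=\max(0,\lambda_{\max}(D))$, it follows that $\tr D\le\mu$ and $k\mu\le|b|^2$. Hence
\[
\tfrac34|\bar E|^2\ge\tfrac34\big((k-4)^2+\mu^2\big)+\tfrac32|b|^2\ge\tfrac32\mu(4-k)+\tfrac32k\mu\ge6\tr D.
\]
Since $\tr E=\eta$, expanding the square gives
\begin{equation}\label{one}
\av_\gamma\big(|R_{\gamma'}|^2-m-14-8\eta\big)=\av_\gamma|E|^2-6\tr D\ge\tfrac14\av_\gamma|E|^2.
\end{equation}
Now $|E|^2\ge\eta^2/(m-1)$, and integration over $SM$ proves \eqref{goal}.

If $\cJ=0$, we are in Case 2. The left side of \eqref{one} is then continuous, nonnegative and of mean zero, so $E=0$ along every geodesic. Thus $R_{\gamma'}$ is parallel with eigenvalues $4,1,\dots,1$. The identity $(\nabla_vR)(\cdot,v)v=0$ for all $v$ implies $\nabla R=0$. The universal cover is therefore a rank one symmetric space, and these eigenvalues identify it as $\CP^n$.\qed

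\section{Preliminaries}\label{s3}

From now on $\Spec^p(M)=\Spec^p(\CP^n)$. By Weyl's law, $M$ has the dimension $m=2n$ and the volume of $\CP^n$. In particular, $M$ is isometric to $\CP^n$ as soon as its universal cover is.

We may assume $p\le n$. Indeed, the Hodge star identifies $p$-forms with $(m-p)$-forms twisted by the orientation bundle, and our arguments apply unchanged to twisted forms. Forms are complexified, and vectors are identified with covectors. We put
\[
r=m-2,\qquad q=p-1,\qquad q'=r-q,\qquad z=q'-q=2(n-p).
\]

\subsection{Heat coefficients and the spectrum of $\CP^n$}
Write $\operatorname{Tr}e^{-t\Delta}\sim(4\pi t)^{-n}\sum_i a_{i,j}t^i$ on $j$-forms. By Patodi \cite{Pa},
\[
a_{1,j}=\Big(\tfrac16\tbinom mj-\tbinom{m-2}{j-1}\Big)\int s.
\]
For $j=p$ the coefficient is nonzero exactly when \eqref{pell} holds, and then $[s]=0$. Also by \cite{Pa}, the difference of the values of $a_{2,j}/\mathrm{Vol}$ on $M$ and on $\CP^n$ is
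\begin{equation}\label{patodi}
\tbinom mj\alpha+\tbinom{m-2}{j-1}\beta+\tbinom{m-4}{j-2}\gamma,
\end{equation}
where
\begin{gather*}
\alpha=\tfrac1{360}[2|R|^2-2|\Ric|^2+5s^2],\qquad
\beta=\tfrac1{12}[-|R|^2+6|\Ric|^2-2s^2],\\
\gamma=\tfrac12[|R|^2-4|\Ric|^2+s^2].
\end{gather*}
Conversely,
\begin{equation}\label{invert}
\cS=60\alpha-6\beta-\tfrac53\gamma,\quad
\cR=30\alpha+3\beta+\tfrac16\gamma,\quad
\cJ=120\alpha+30\beta+\tfrac{20}3\gamma.
\end{equation}

For $0\le d<n$, let $\Sigma_d$ be the positive spectrum of $\CP^n$ on the primitive $d$-forms annihilated by $\partial^*$ and $\bar\partial^*$. By the K\"ahler identities, the spectrum on coexact $j$-forms, $j<n$, is $\Sigma_0\sqcup\dots\sqcup\Sigma_j$. By Ikeda--Taniguchi \cite[Theorem 5.2]{IT}, the elements of $\Sigma_d$ have the form
\begin{equation}\label{model}
k^2+c_d,\qquad c_d=-(n-d)^2,\qquad k\in\mathbb N,\quad k\equiv n-d\pmod2.
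\end{equation}
Thus the positive part of $\Spec^p(\CP^n)$ consists of two copies of each $\Sigma_d$ with $d<p$ and, if $p<n$, one copy of $\Sigma_p$. The Weyl density of $\Sigma_d$, relative to that of functions, is
\[
N_d=\tbinom{m-1}d-\tbinom{m-1}{d-1}=\tbinom rd-\tbinom r{d-2}.
\]

Let $\omega$ be the $2$-form of an orthogonal complex structure on $\mathbb R^r$, and let $L=\omega\wedge$. The operator
\[
Q^\omega=-4LL^*-(n-j)^2\quad\text{on }\Lambda^j\mathbb R^r
\]
is essentially the pairing Hamiltonian of nuclear physics. It acts by $c_d$ on the Lefschetz summand $L^i\mathrm{Prim}^d$, which has dimension $N_d$.

\subsection{The wave group}
Let $P=\sqrt{\Delta+1}$. Egorov's theorem for bundles \cite{JS} says that conjugation by $e^{itP}$ moves principal symbols by parallel transport along the geodesic flow. If $\phi_t=\mathrm{id}$, then $e^{itP}$ is a classical pseudodifferential operator \cite{DG}. The next two paragraphs adapt an argument of \cite{LX}.

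By \eqref{model}, $e^{2\pi iP}-1$ is compact on $p$-forms. Hence $\phi_{2\pi}=\mathrm{id}$, and the holonomy over time $2\pi$ acts by a scalar on $\Lambda^p$. If $p\ge1$, this holonomy is then scalar itself, and it is trivial because it fixes $v$. In that case we work on forms of all degrees; if $p=0$ we work on functions. The principal symbol of $e^{2\pi iP}$ is central and equals $1$ on $\Lambda^p$, so it is $1$.

Let $K$ be the function of $\Delta$ obtained by rounding the eigenvalues of $P$ to the nearest integer. Modulo smoothing operators $K=P-(2\pi i)^{-1}\log e^{2\pi iP}$, so $K-P$ is pseudodifferential of order $-1$. Hence
\[
\cQ=\Delta-K^2
\]
has order $0$. Let $Q(v)$, $v\in SM$, be its principal symbol. On $p$-forms, outside a finite-dimensional space, $\cQ$ has only the eigenvalues $c_d$, and $e^{i\pi K}=(-1)^{n-d}$ on the corresponding eigenspaces. So on $p$-forms $e^{i\pi K}$ is a polynomial in $\cQ$ modulo smoothing operators. Egorov's theorem at time $\pi$ now gives
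\begin{equation}\label{period}
\phi_\pi=\mathrm{id}.
\end{equation}

For the rest of this section we assume that
\begin{equation}\label{star}
n\ge3,\qquad 1\le p<n,\qquad\text{and either }(n-p)^2>n\text{ or }p=2.
\end{equation}
Then $H^2=1$, and $e^{i\pi K}$ is a pseudodifferential involution on all forms, with symbol $\pm\Lambda H$. By Weyl's law, $Q$ has on $\Lambda^p$ the eigenvalues $c_d$, with multiplicity $2N_d$ for $d<p$ and $N_p$ for $d=p$.

Let $\cC_k$ be the span of the products of $k,k-2,\dots$ operators of the form $e\wedge$ or $\iota_e$. Let $\dagger$ be the algebra automorphism that interchanges $e\wedge$ and $\iota_e$ for real $e$.

\begin{lemma}\label{quartic}
The symbol $Q$ is Hermitian, preserves degrees and is parallel along the flow. It commutes with $v\wedge$, $\iota_v$ and $\Lambda H$. Moreover $Q\in\cC_4$ and $Q^\dagger=Q$.
\end{lemma}

\begin{proof}
The first two sentences hold because $\cQ$ is a real function of $\Delta$, and so commutes with $P,d,\delta$ and $e^{i\pi K}$.

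Use local coordinates and an orthonormal frame. By the Weitzenb\"ock formula, the terms of degree $2,1,0$ in the symbol of $\Delta$ lie in $\cC_0,\cC_2,\cC_4$. The same then holds for the terms $p_1,p_0,p_{-1}$ of $P$. Let $A$ be exterior or interior multiplication by a $1$-form. The symbol $a_0+a_{-1}+\cdots$ of $A(t)=e^{itP}Ae^{-itP}$ satisfies
\begin{align*}
\dot a_0&=\{p_1,a_0\}+i[p_0,a_0],\\
\dot a_{-1}&=\{p_1,a_{-1}\}+i[p_0,a_{-1}]+i[p_{-1},a_0]+\cdots.
\end{align*}
The omitted terms are scalar multiples of derivatives of $a_0$, and products of a derivative of $p_0$ with a derivative of $a_0$. The conditions $a_0\in\cC_1$, $a_{-1}\in\cC_3$ do not depend on the coordinates or the frame. They persist for all $t$, since $[\cC_{2i},\cC_k]\subset\cC_{2i+k-2}$.

The principal symbol of $A(2\pi)-A$ is $\pi i[Q,a_0]/|\xi|$. Hence $[Q,\cC_1]\subset\cC_3$. Commutators with the generators act on the even part of a Clifford algebra as contractions act on an exterior algebra. So $Q\in\cC_4$.

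Finally, $\dagger$ is conjugation by the Clifford volume element, which is locally defined and commutes with $\Delta$. The transport equations are therefore $\dagger$-invariant. So $Q^\dagger-Q$ is central, and it vanishes because its trace does.
\end{proof}

Let $\Res$ be the noncommutative residue \cite{Wo}. It is a trace, and it is the integral of a local density. If a pseudodifferential projection $\Pi$ commutes with $\Delta$, then $\Res(\Pi K^j)$ and $\Res(\Pi\Delta^j)$ are residues of zeta functions. So they depend only on the spectrum of $\Delta$ on the range of $\Pi$. For $i<n$, $\Res(\Pi\Delta^{i-n})$ is a universal nonzero multiple of the coefficient of $t^{i-n}$ in $\operatorname{Tr}(\Pi e^{-t\Delta})$.

\begin{lemma}\label{res}
Let $\Pi,\Pi'$ be pseudodifferential orthogonal projections commuting with $K$. Suppose that the ranges of their symbols are related by an isomorphism that is parallel along the flow, and is possibly defined only up to sign. Then $\Res(\Pi K^j)=\Res(\Pi'K^j)$ for all $j\in\mathbb Z$.
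\end{lemma}

\begin{proof}
Suppose first that there is no sign ambiguity. Choose $T_0=\Pi'T_0\Pi$ with the given isomorphism as its symbol. The mean $T$ of $e^{itK}T_0e^{-itK}$ over $[0,2\pi]$ has the same symbol and commutes with $K$. It has a parametrix $T'$ with $T'T=\Pi$ and $TT'=\Pi'$ modulo smoothing operators. The trace property gives the claim.

In general the sign defines a real line bundle on $SM$, which comes from a flat line bundle $\ell$ on $M$. Work modulo smoothing operators, and twist the target of $T_0$, together with $\Pi'$ and $K$, by $\ell$. This changes neither local symbols nor residues. The evolution of $T_0$ is given by the same transport equations along geodesics as before. It is still $2\pi$-periodic, because $\ell$ has trivial holonomy on a loop traversed twice. So the same averaging applies.
\end{proof}

\subsection{The holonomy}
Let $\binom mp\chi_p(j)$ be the coefficient of $t^p$ in $(1-t)^j(1+t)^{m-j}$.

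\begin{proposition}\label{kraw}
Assume \eqref{star}. Then $\chi_p(2)\neq0$. If $0\le j\le n$ and $|\chi_p(j)|=|\chi_p(2)|$, then $j=2$ or $(p,n,j)=(2,4,4)$.
\end{proposition}

For small $n$ we also need the Bott--Samelson theorem (see \cite{FLS}). By \eqref{period}, it says that the universal cover of $M$ is compact and has the integral cohomology ring of a compact rank one symmetric space. If $p=2$, the cover carries a nonzero harmonic $2$-form, so its ring is that of $\CP^n$. If also $n$ is even, the Lefschetz fixed point theorem shows that $M$ is simply connected.

\begin{lemma}\label{hol}
The $(-1)$-eigenspace of $H$ has dimension $r$.
\end{lemma}

\begin{proof}
Since $H_{-v}=H_v$, the eigenspaces form bundles $E_\pm$ over the projective bundle $\mathbb P(TM)$. The tautological line bundle $\lambda$ lies in $E_+$. Let $j$ be the rank of $E_-$. The trace of the symbol of $e^{i\pi K}$ on $\Lambda^p$ gives
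\[
\tbinom mp|\chi_p(j)|=\big|\tbinom rp-2\tbinom r{p-1}+\tbinom r{p-2}\big|=\tbinom mp|\chi_p(2)|.
\]
As $|\chi_p(m-j)|=|\chi_p(j)|$, it remains to exclude $(p,n,j)=(2,4,4)$ and $j=2$.

In the first case $M$ has the cohomology ring of $\CP^4$, and Wu's formula gives $w(M)=(1+a)^5$. Put $f(y)=y^8+ay^6+a^4$ and $x=w_1(\lambda)$. Then $H^*(\mathbb P(TM);\mathbb F_2)=\mathbb F_2[a,x]/(a^5,f(x))$. The polynomials $f_\pm(y)=\sum w_i(E_\pm)y^{4-i}$ lift uniquely to homogeneous elements of $\mathbb F_2[a,x,y]$, and $f_+(x)=0$. Hence
\[
f_+f_-=f(y)+f(x)=(y+x)^2\big((y+x)^6+a(y^2+xy+x^2)^2\big).
\]
The last factor is linear in $a$ with coprime coefficients, so it is irreducible. It has degree $6>4$ in $y$, a contradiction.

Now suppose $j=2$. On a fibre $F=\RP^{m-1}$, every plane bundle is a sum of line bundles. A trivial summand of $E_-|_F$ would give an even unit tangent field on $S^{m-1}$. Such a map has even degree and is homotopic to the identity, which is impossible. So $E_-|_F=2\lambda$ on every fibre.

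Define $h\colon F\to M$ by $h([v])=\gamma_v(\pi/2)$, and put $\xi=h^*TM$. The parallel transports to $h([v])$ along $\gamma_v$ and $\gamma_{-v}$ differ by $H$. Hence
\[
\xi\cong E_+\oplus(E_-\otimes\lambda),\qquad\text{so}\quad \xi=m+2-2\lambda\ \text{ in }KO(F).
\]
Pull $E_-$ back to a bundle $E'$ on $\mathbb P(\xi)$, and let $\lambda'$ be the tautological bundle there. On the fibres, $E'$ is $2\lambda'$. On the section $[v]\mapsto[\gamma_v'(\pi/2)]$, the bundle $E'$ is $E_-\otimes\lambda$, which is trivial, while $\lambda'$ is $\lambda$. The fibre and the section generate $\pi_1(\mathbb P(\xi))=\mathbb Z_2^2$, and $H^2(\mathbb P(\xi);\mathbb Q)=0$. So $E'$ is orientable and flat, and $E'\cong2(\lambda'\otimes\lambda)$.

On the sphere bundle $S(\xi)$ the bundle $\lambda'$ is trivial. There we obtain an embedding of $\lambda$ in $\xi$ orthogonal to the tautological vector. This is a fibre map $S(\xi)\to S(\xi\otimes\lambda)$ of degree $\pm1$, hence a fibre homotopy equivalence. Thus $\xi\otimes\lambda-\xi=(m+4)(\lambda-1)$ vanishes in $J(\RP^{m-1})$. By Adams \cite{Ad}, $\lambda-1$ has order $2^\varphi$ there, where $\varphi$ counts the integers $0<i<m$ congruent to $0,1,2,4$ modulo $8$. This order is $8$ for $m=6,8$ and exceeds $m+4$ for $m\ge10$. It never divides $m+4$, a contradiction.
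\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{second}}\label{s4}

Assume \eqref{star} until further notice. By Lemma \ref{hol}, the tangent space is $\mathbb Rv\oplus\mathbb Ru\oplus N$, where $N=E_-$ and the unit vector $u$ is defined up to sign. Hence
\begin{equation}\label{pieces}
\Lambda^p=\Lambda^{q+1}N\oplus(v\wedge\Lambda^qN)\oplus(u\wedge\Lambda^qN)\oplus(v\wedge u\wedge\Lambda^{q-1}N).
\end{equation}
These are the symbol ranges of the projections obtained by prescribing the sign of $e^{i\pi K}$ and taking exact or coexact forms. The summands containing $v$ correspond to exact forms. The same holds in every degree.

Denote the restrictions of $Q$ to the four summands by $Q_+,Q_v,Q_u,Q_-$, viewed as operators on exterior powers of $N$. The two eigenspaces of $\Lambda^pH$ have different dimensions, because $\chi_p(2)\ne0$. Therefore, with $\sim$ denoting isospectrality,
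\begin{equation}\label{iso}
Q_v\oplus Q_u\sim Q^\omega|_{\Lambda^q\oplus\Lambda^q},\qquad
Q_+\oplus Q_-\sim Q^\omega|_{\Lambda^{q+1}\oplus\Lambda^{q-1}}.
\end{equation}

Let $(e_a)$ be an orthonormal basis of $N$, and write $e_a$ also for $e_a\wedge$. For endomorphisms $A$ of $N$ and $W$ of $\Lambda^2N$, put
\[
\widehat A=\sum A_{ab}e_a\iota_b,\qquad \widehat W=\sum_{a<b,\,c<d}W_{ab,cd}\,e_ae_b\iota_d\iota_c.
\]
By Lemma \ref{quartic}, $Q=Q'+(u\wedge\iota_u)Q''$ with degree-preserving $Q'\in\cC_4(N)$ and $Q''\in\cC_2(N)$, and $Q'+Q''=Q'^\dagger$. Separating traces, we can write uniquely
\[
Q'|_{\Lambda^jN}=\mu(j)+\widehat A_j+\widehat W,\qquad A_j=A_0-2jB.
\]
Here $\mu$ is a polynomial of degree at most $2$, the matrices $A_0,B$ are traceless Hermitian, and $W$ is Hermitian with zero contraction. The corresponding data of $Q'^\dagger$ are $\mu(r-j)$, $-\overline{A_{r-j}}$ and $\overline W$. Since $Q'^\dagger-Q'\in\cC_2$, both $B$ and $W$ are real. With $A=A_q$ and $A'=2zB-\overline A$, we obtain
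\begin{equation}\label{normal}
\begin{aligned}
Q_+&=\mu(q+1)+\widehat A-2\widehat B+\widehat W,& Q_v&=\mu(q)+\widehat A+\widehat W,\\
Q_-&=\mu(q'+1)+\widehat{A'}+2\widehat B+\widehat W,& Q_u&=\mu(q')+\widehat{A'}+\widehat W.
\end{aligned}
\end{equation}
The scalar terms are the mean eigenvalues. They are constant on $SM$, since the eigenvalues lie in a finite set.

\begin{lemma}\label{three}
Let $i\in\{0,2\}$, $q\ge\max(1,i)$ and $x_j=\binom{r-2i}{j-i}\big(a+b(r-2j)^2\big)$. If $x_q=0$ and $x_{q-1}+x_{q+1}=0$, then $a=b=0$.
\end{lemma}

\begin{proof}
Put $y_j=\binom{r-2i}{j-i}$. We have $a=-bz^2$ and $b\big((z+1)y_{q-1}-(z-1)y_{q+1}\big)=0$. Now $y_{q+1}>(q'/q)y_{q-1}$. Also $q'/q\ge(z+1)/(z-1)$, because \eqref{star} gives $z(z-1)\ge2q$. So $b=0$.
\end{proof}

\begin{lemma}\label{means}
Let $p\ge2$. Each of $Q_+,Q_v,Q_u,Q_-$ has the same mean eigenvalue as $Q^\omega$ in the corresponding degree.
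\end{lemma}

\begin{proof}
The construction applies to $\CP^n$ itself, where the claim follows from the description of the spectrum. Let $\nu$ be the difference of the polynomials $\av_{SM}\mu$ for $M$ and for $\CP^n$. We show that $\nu=0$. Write $\nu(j)=\nu_0(j)+\sigma(r-2j)$, with $\nu_0$ affine in $(r-2j)^2$. Taking traces in \eqref{iso} gives
\begin{equation}\label{traces}
\nu_0(q)=0,\qquad \tbinom r{q+1}\nu(q+1)+\tbinom r{q-1}\nu(q'+1)=0.
\end{equation}

Suppose first that $p=2$ or that \eqref{pell} fails. We claim that $Q_v=Q_u$. For $p=2$ both equal $c_1$. Otherwise $p<(1-1/\sqrt3)n$, so $q<0.22\,r$. The $c_q$-eigenspaces of $Q_v$ and $Q_u$ have total codimension $2\binom r{q-2}$, which bounds the rank of $Q_v-Q_u$. This difference is $\widehat C$ for a Hermitian matrix $C$. If $C\ne0$, its rank is at least $\binom{r-2}{q-1}$: either $C$ is scalar, or we pair the monomials containing exactly one of two eigenvectors with different eigenvalues. But
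\[
\tbinom{r-2}{q-1}\Big/\tbinom r{q-2}=\frac{q'(q'+1)(q'+2)}{r(r-1)(q-1)}>\frac{0.78^3}{0.22}>2.
\]
This proves the claim. So $\sigma=0$, and \eqref{traces} and Lemma \ref{three} give $\nu_0=0$.

Now suppose that $p>2$ and that \eqref{pell} holds. Then $[s]=0$, so $\Res\Delta^{1-n}$ agrees for $M$ and $\CP^n$ in \emph{every} degree. Moreover
\[
\Res\Delta^{1-n}=\Res K^{2-m}+(1-n)\Res(\cQ K^{-m}),
\]
and the last residue is a fixed nonzero multiple of $\av\tr Q$. Let $\rho_j$ be the difference for $M$ and $\CP^n$ of $\Res(\Pi K^{2-m})$, where $\Pi$ has symbol range $\Lambda^jN$. By Lemma \ref{res}, we get the same number after multiplying this range by $v$, $u$ or $v\wedge u$. Summing over all degrees, we find a constant $c\ne0$ such that
\[
c(1+t)^2\sum_j\rho_jt^j=(1+t)\sum_j\tbinom rj\big(\nu(j)+t\,\nu(r-j)\big)t^j.
\]
Since $\sum_j\binom rj(r-2j)t^j=r(1-t)(1+t)^{r-1}$, this says that
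\[
c\rho_j=\tbinom rj\Big(\nu_0(j)+\sigma\frac{(r-2j)^2-r}{r-1}\Big).
\]
The residues on the two eigenspaces of $e^{i\pi K}$ in degree $p$ are determined by $\Spec^p$. Hence $\rho_q=0$ and $\rho_{q-1}+\rho_{q+1}=0$. By Lemma \ref{three}, the last bracket vanishes identically. At $j=q$, \eqref{traces} gives $\sigma(z^2-r)=0$. As $z^2>2m$, we get $\sigma=0$, and then $\nu_0=0$.
\end{proof}

The main algebraic step is the following.

\begin{proposition}\label{algebra}
Let $p\ge2$. For each $v$ there is an orthogonal complex structure $\omega$ on $N$, unique up to sign, such that $Q_+,Q_v,Q_u,Q_-$ are the restrictions of $Q^\omega$.
\end{proposition}

\begin{lemma}\label{separate}
Under \eqref{star} we have $[s]=0$ and
\begin{equation}\label{twoeq}
\tbinom{m-1}j\alpha+\tbinom{m-3}{j-1}\beta+\tbinom{m-5}{j-2}\gamma=0\qquad\text{for }j=p-1\text{ and }j=p.
\end{equation}
\end{lemma}

\begin{proof}
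Split the $c_d$-eigenbundle of $Q$ on $\Lambda^p$ into its exact and coexact parts by \eqref{pieces}. By Proposition \ref{algebra}, the exact part is zero for $d=p$. For $d<p$ it is mapped isomorphically onto the coexact part by $u\wedge\iota_v$ if $p-d$ is odd, and by $\omega\wedge\iota_u\iota_v$ if $p-d$ is even. For $p=1$ these statements follow directly from \eqref{iso}. The isomorphisms are defined up to sign, and they are parallel along the flow because $H$ and $Q$ are.

On the $c_d$-eigenspace of $\cQ$ we have $\Delta=K^2+c_d$. By Lemma \ref{res}, for $d<p$ the exact forms carry exactly half of the residue of $\Delta^{i-n}$ on this space. For $d=p$ they carry none. The same is true on $\CP^n$. Since $n\ge3$, the first three heat coefficients of $M$ and $\CP^n$ therefore agree on exact $p$-forms. So they agree on coexact $j$-forms for $j=p-1$ and $j=p$.

These coefficients are $\sum_{l\le j}(-1)^{j-l}a_{i,l}$. For $i=2$, \eqref{patodi} gives \eqref{twoeq}. For $i=1$ we get $\big((m-1)(m-2)-6t_j\big)[s]=0$, where $t_j=j(m-1-j)$. As $t_{p-1}\ne t_p$, it follows that $[s]=0$.
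\end{proof}

\begin{proposition}\label{sign}
Let $n\ge3$, $1\le p<n$, $|n^2-3(n-p)^2|\ge n$ and $(p,n)\ne(2,8)$. Then \eqref{ineq}, \eqref{invert} and \eqref{twoeq} imply $\cJ=0$.
\end{proposition}

We now drop the standing assumption \eqref{star}. By \eqref{period} and Proposition \ref{curv}, it suffices in each case to prove $[s]=0$ and $\cJ=0$.

\begin{proof}[Proof of Theorem \ref{main}]
Combine Lemma \ref{separate} with Propositions \ref{curv} and \ref{sign}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
The same argument applies for $n\ge3$ with $n\ne5,8$. Let $n=2$. Then \eqref{pell} holds, so $[s]=0$. By the Bott--Samelson theorem, $M$ has Euler characteristic $3$ and signature $\pm1$. The Gauss--Bonnet formula gives $\gamma=0$, and \eqref{patodi} gives $\beta=-3\alpha$. So $\cR=21\alpha\ge0$, while $[|\mathrm{Weyl}|^2]=2\cR-\frac23\cS=-10\alpha$. The latter is nonnegative by the signature formula, since $\CP^2$ is self-dual. Hence $\alpha=0$ and $\cJ=0$.
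\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
(1) We may assume $1\le p<p'\le n$. For $n\le3$, Theorem \ref{main} or the proof of Corollary \ref{two} applies to one of the two degrees. So let $n\ge4$. One of the degrees satisfies \eqref{pell}, so $[s]=0$.

Suppose $(n-p)^2>n$. The left side of \eqref{twoeq}, divided by $\binom{m-1}j$, is a polynomial of degree at most $2$ in $t_j$. By Lemma \ref{separate} it equals $\tau(t_j-t_{p-1})(t_j-t_p)$ for some $\tau$. The equation in degree $p'$ says that a positive combination of its values at $j=p'-1$ and $j=p'$ is zero. Since $t_{p'-1}\ge t_p$ and $t_{p'}>t_p$, we get $\tau=0$. So $\alpha=\beta=\gamma=0$.

Otherwise $y=p(m-p)$ and $y'=p'(m-p')$ both lie within $m/4$ of $k/4$, where $k=m(m-1)$. The vanishing of \eqref{patodi} in both degrees gives
\[
(\alpha,\beta,\gamma)=\tau\big(yy',\,-k(y+y'-m+1),\,k(m-2)(m-3)\big).
\]
By \eqref{invert},
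\begin{align*}
\cS+2\cR&=\tau\big(120yy'-\tfrac43k(m-2)(m-3)\big),\\
\cJ&=\tau\big(120(y-\tfrac k4)(y'-\tfrac k4)-\tfrac56k(m^2-5m-12)\big).
\end{align*}
The first bracket is positive. The second is negative, since $9m<(m-1)(m^2-5m-12)$ for $m\ge8$. So \eqref{ineq} forces $\tau=0$.

(2) If \eqref{pell} fails, Theorem \ref{main} applies. Otherwise $[s]=0$, so $\Ric=(m+2)g$, and \eqref{patodi} becomes
\[
\Big(\tfrac1{180}\tbinom mp-\tfrac1{12}\tbinom{m-2}{p-1}+\tfrac12\tbinom{m-4}{p-2}\Big)[|R|^2]=0.
\]
The coefficient is $1/180$ for $p=0$ and $(m-15)/180$ for $p=1$. For $2\le p\le n$ it vanishes only at $(p,m)=(2,16)$, by the computation in \cite[\S5.1]{Li}, which does not use the parity of $p$. Hence $\cJ=0$.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{kraw}}
We use the classical relations $\chi_p(j)=\chi_j(p)$ and
\[
(m-i)\chi_{i+1}(l)=x\chi_i(l)-i\chi_{i-1}(l),\qquad x=m-2l.
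\]
They give
\[
\chi_1(l)=\frac xm,\qquad \chi_2(l)=\frac{x^2-m}{m(m-1)},\qquad \chi_3(l)=\frac{x(x^2-3m+2)}{m(m-1)(m-2)}.
\]
The case $p=1$ is clear. For $p=2$ we have $\chi_2(2)\ne0$. A solution $j\ne2$ requires $(m-2j)^2+(m-4)^2=2m$, which forces $m=8$ and $j=4$.

Let $p\ge3$, so that $z^2>2m$. Put $\kappa=\chi_p(2)=\chi_2(p)$. Then $1/(m-1)<\kappa<\chi_p(1)<\chi_p(0)$. For $3\le j\le n$ put $l=\max(p,j)$, so that $0\le x\le z$. Then $|\chi_2(l)|\le\kappa$. Also $|\chi_3(l)|<\kappa$. This is immediate if $x^2\ge3m-2$, and otherwise $x(3m-2-x^2)<2m^{3/2}\le m(m-2)$. For $i<l$ we have $x+i<m-i$, so the recurrence gives $|\chi_i(l)|<\kappa$ for $3\le i\le l$. Take $i=\min(p,j)$.\qed

\subsection{Proof of Proposition \ref{algebra}}
By its reality and unitary invariance, $Q^\omega$ is in each degree a scalar plus $\widehat W_0$, where $W_0$ is the traceless part of $-4\,\omega\otimes\omega$ on $\Lambda^2$. By Lemma \ref{means}, these scalars are the ones in \eqref{normal}. On $\Lambda^j$ the scalars, the operators $\widehat A$ with $A$ traceless, and the operators $\widehat W$ with $W$ contraction-free are mutually orthogonal, and
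\[
\tr\widehat A^2=\tbinom{r-2}{j-1}|A|^2,\qquad \tr\widehat W^2=\tbinom{r-4}{j-2}|W|^2.
\]
Put $\Theta=|A|^2+|A'|^2$ and $w=|W_0|^2-|W|^2$. The traces of the squares in the first relation of \eqref{iso} give
\begin{equation}\label{var}
\Theta=\frac{2(q-1)(q'-1)}{(r-2)(r-3)}\,w.
\end{equation}
Since $\overline A+A'=2zB$, we also have $\Theta\ge2z^2|B|^2$.

\smallskip\noindent\textbf{Step 1: $A=A'=B=0$ and $w=0$.}
If $q=1$, then \eqref{var} gives $\Theta=0$, and the second relation of \eqref{iso} gives $w=0$. Let $q\ge2$. We exploit the integrality of the eigenvalues. The polynomial $F(x,y)=(x-y)^2+2(x+y)+1$ satisfies
\[
F(-t^2,-t'^2)=\big((t-t')^2-1\big)\big((t+t')^2-1\big).
\]
Hence $F(c_d,c_{d'})\ge0$ when $d-d'$ is odd, with equality when $d-d'=\pm1$.

Let $X=\mu_X+\widehat A_X+\widehat W$ act on $\Lambda^{j+1}$, and let $Y=\mu_Y+\widehat A_Y+\widehat W$ act on $\Lambda^j$. Choose orthonormal eigenvectors $\varphi_k$ of $X$ and $\psi_l$ of $Y$, with eigenvalues $x_k$ and $y_l$. Put
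\begin{align*}
\mathcal E(X,Y)&=\sum_{a,k,l}|\langle\varphi_k,e_a\wedge\psi_l\rangle|^2F(x_k,y_l)\\
&=(j+1)\tr(X+1)^2+(r-j)\tr(Y^2+2Y)-2\tr\Big(X\sum_ae_aY\iota_a\Big).
\end{align*}
We have $\sum_ae_aY\iota_a=(j+1)\mu_Y+j\widehat A_Y+(j-1)\widehat W$. The trace formulas above then show that $\mathcal E(X,Y)$, divided by $(j+1)\binom r{j+1}$, equals
\[
F(\mu_X,\mu_Y)+\frac{j(r-j-1)}{r(r-1)}\Big(|A_X-A_Y|^2+\frac{|A_X|^2}j+\frac{|A_Y|^2}{r-j-1}+\frac{2|W|^2}{r-2}\Big).
\]

By \eqref{iso}, both $\mathcal E(Q_+,Q_v)$ and $\mathcal E(Q_u,Q_-)$ are nonnegative. For $Q^\omega$ both vanish, because $e_a\wedge$ commutes with $L$ and maps $\mathrm{Prim}^d$ into $\mathrm{Prim}^{d+1}\oplus L\,\mathrm{Prim}^{d-1}$. Subtracting, we obtain
\begin{align*}
\frac{2w}{r-2}&\le4|B|^2+\frac{|A-2B|^2}q+\frac{|A|^2}{q'-1},\\
\frac{2w}{r-2}&\le4|B|^2+\frac{|A'|^2}{q-1}+\frac{|A'+2B|^2}{q'}.
\end{align*}
Add these, and use $|x+y|^2/k\le|x|^2/(k-1)+|y|^2$ with $k=q$ and $k=q'$. This gives
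\[
\frac{4w}{r-2}\le16|B|^2+\frac{(r-2)\Theta}{(q-1)(q'-1)}.
\]
By \eqref{var} and the identity $4(q-1)(q'-1)=(r-2)^2-z^2$,
\[
(r-4)\Theta\le16(q-1)(q'-1)|B|^2\le\frac{2\big((r-2)^2-z^2\big)}{z^2}\,\Theta.
\]
If $\Theta\ne0$, this says $z^2\le2(r-2)$, contrary to $z^2>2m$. So $\Theta=0$, and hence $B=0$ and $w=0$.

\smallskip\noindent\textbf{Step 2: identification of $W$.}
Let $x_j$ be the trace of $\widehat W^3-\widehat W_0^3$ on $\Lambda^j$. By Step 1 and \eqref{iso}, $x_q=0$ and $x_{q-1}+x_{q+1}=0$. We claim that $x_2=0$. For $q=1$ this is immediate, since $x_0=0$.

For $q\ge2$, consider the polynomial $\sum_jx_jt^j$. It is divisible by $t^2$, and $x_j=x_{r-j}$ by $\dagger$-invariance. It is also divisible by $(1+t)^{r-6}$, because each monomial that contributes to the trace involves at most six basis vectors. So it is a combination of $t^2(1+t)^{r-4}$ and $t^3(1+t)^{r-6}$. Thus $x_j$ has the form in Lemma \ref{three} with $i=2$, and the claim follows.

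On $\Lambda^2N$, the traceless operators $W$ and $W_0$ now have the same second and third moments. Among real vectors with sum zero and given norm, the sum of cubes is least exactly when all entries but one are equal and positive \cite{Ok}. The spectrum of $W_0$ has this form, so $W$ has the same spectrum. Therefore $W$ is the traceless part of $-4\,\omega\otimes\omega$ for a real $2$-form $\omega$ with $|\omega|^2=r/2$, unique up to sign. Since $W$ has zero contraction, the skew endomorphism defined by $\omega$ has square $-1$.\qed

\subsection{Proof of Proposition \ref{sign}}
Put $U=6(p-1)(m-p-1)$ and $X=(m-1)(m-4)$, so that $X+2=(m-2)(m-3)$. The solutions of \eqref{twoeq} are
\[
(\alpha,\beta,\gamma)=\tau\Big(\tfrac1{36}U(U+6m-6),\ -\tfrac13(m-1)(m-2)U,\ X(X+2)\Big).
\]
By \eqref{invert},
\begin{align*}
3\cS&=\tau\big(5U^2+6(m-1)(m+3)U-5X(X+2)\big),\\
6\cR&=\tau\big(5U^2-6(m-1)(m-7)U+X(X+2)\big),\\
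3\cJ&=10\tau\big((U-X)(U-2X)+4X\big).
\end{align*}
We show that $\tau=0$. Since $U=6(n-1)^2-6(n-p)^2$, the hypothesis says that $U\ge X+2$ or $U\le(m-1)(m-6)$.

\smallskip\noindent\textbf{Case 1: $U\ge X+2$.}
Here $2\le p<n$, so $6(m-3)\le U\le6n(n-2)\le2X-2$. The coefficient of $\tau$ in $3\cJ$ is therefore at most $10(2X+4)\le20U$. The coefficient of $\tau$ in $3(\cS+2\cR)$ is
\[
10U^2+60(m-1)U-4X(X+2)\ge U\big(6U+8+60(m-1)\big)>80(m-1)U.
\]
So $\cS+2\cR\ge0$ gives $\tau\ge0$, and the last inequality of \eqref{ineq} gives $\tau\le0$.

\smallskip\noindent\textbf{Case 2: $U=(m-1)t$ with $0\le t\le m-6$.}
Here $U<X$, so $\cJ\ge0$ gives $\tau\ge0$. We have $3\cS=\tau(m-1)f(t)$ and $6(m\cR-\cS)=\tau(m-1)(m-2)h(t)$, where
\begin{align*}
f(t)&=(m-1)\big(5t^2+6(m+3)t\big)-5(m-2)(m-3)(m-4),\\
h(t)&=(m-1)\big(5t^2-6(m-3)t\big)+(m+10)(m-3)(m-4).
\end{align*}
It suffices to show that $f(t)<0$ or $h(t)<0$.

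If $p=1$, then $t=0$ and $f(0)<0$. If $p=2$, then $m\ge12$ and
\begin{align*}
(m-1)f(t)&=-(m-3)(m-16)(5m^2+9m-38),\\
(m-1)h(t)&=(m-3)(m-16)(m^2-15m+38).
\end{align*}
So $h(t)<0$ for $m=12,14$, and $f(t)<0$ for $m\ge18$.

If $p\ge3$, then $t\ge12(m-4)/(m-1)$, which forces $m\ge16$. The function $f$ is increasing for $t\ge0$. The function $h$ is convex, and $h(m-6)=-2(m-12)(m+2)<0$. For $16\le m\le24$ we have $t\ge(m-4)/2$ and
\[
h\big(\tfrac{m-4}2\big)=-\tfrac14(m-4)(3m^2-51m+136)<0,
\]
so $h(t)<0$. For $m\ge26$,
\begin{align*}
f\big(\tfrac{m-4}3\big)&=-\tfrac19(m-4)(22m^2-236m+304)<0,\\
h\big(\tfrac{m-4}3\big)&=-\tfrac19(m-4)(4m^2-110m+304)<0.
\end{align*}
So $f(t)<0$ if $t\le(m-4)/3$, and $h(t)<0$ otherwise.\qed

\end{document}
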